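\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}\newcommand{\B}{\mathbb B}
\newcommand{\w}{\omega}\newcommand{\we}{\wedge}
\newcommand{\la}{\lambda}\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}\newcommand{\vt}{\vartheta}
\newcommand{\cS}{\mathcal S}\newcommand{\cH}{\mathcal H}
\newcounter{st}[section]
\renewcommand{\thest}{\arabic{section}.\arabic{st}}
\newenvironment{stm}[1]{\refstepcounter{st}\bigbreak\noindent
  \textbf{\thest\ #1}\ \itshape}{\par\medbreak}
\newcommand{\nit}[1]{\smallbreak\noindent\textit{#1.}\ }
\newcommand{\qed}{\hfill$\square$\medbreak}

\begin{document}

\title{\bf Half-flat structures and $G_2$ metrics on spin manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that half-flat $SU(3)$-structures on a closed 6-manifold satisfy the
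parametric $h$-principle, with arbitrary prescribed cohomology classes, and that
those induced from a metric with holonomy equal to $G_2$ are dense among them.
We also show that every open spin 7-manifold carries a metric with holonomy
$G_2$.
\end{abstract}

\section*{Introduction}

An $SU(3)$-structure on an oriented 6-manifold $M$ is specified by a 2-form $\w$
and a complex volume form $\psi_++i\psi_-$, which define a Riemannian metric and
satisfy
\begin{equation}\label{compat}
\w\we\psi_+=0,\qquad \psi_+\we\psi_-=\tfrac23\w^3.
\end{equation}
Such a structure exists precisely when $M$ is spin. Chiossi and
Salamon~\cite{CS} call it \textit{half-flat} if
\begin{equation}\label{hf}
d\psi_+=0,\qquad d(\w^2)=0.
\end{equation}
Their Theorem~4.2, which rests on Hitchin's evolution equations~\cite{Hit},
associates to a half-flat manifold $M$ a metric on $M\times I$ with holonomy
contained in $G_2$. Bryant~\cite{Bry} showed that a real analytic half-flat
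structure does extend to such a metric, whereas a smooth one need not.

This paper determines the scope of the hypothesis of that theorem. Known
half-flat structures come mostly from symmetry~\cite{Con,FS,MS} or from
hypersurfaces in known $G_2$-manifolds, and there are obstructions to the
existence of invariant ones~\cite{Con,FS}. We show that on a closed manifold
there is no obstruction beyond the spin condition, even in families. For
\textit{any} classes in $H^3(M,\R)$ and $H^4(M,\R)$, the half-flat structures
for which $\psi_+$ and $\frac12\w^2$ represent these classes form a space weakly
homotopy equivalent to that of all $SU(3)$-structures (Theorem~\ref{main}).

The closest earlier results that we know of are the $h$-principle of Crowley and
Nordstr\"om~\cite{CN} for coclosed $G_2$-structures, its analogue for closed
$SL(3,\mathbb C)$ 3-forms recorded by Donaldson~\cite{Don}, and Mayther's
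$h$-principles~\cite{May} for closed stable forms, which include 4-forms in six
dimensions. These deal with open conditions, and solve the two equations
\eqref{hf} separately. The relations \eqref{compat} impose seven further
nonlinear equations.

We begin with the algebra of these seven equations. The method of~\cite{CN} then
provides closed forms that satisfy them approximately. To remove the error, we
add waves of high frequency whose interaction makes the linearized equations
solvable, with bounds independent of the approximate solution. The use of
oscillations to produce a prescribed quadratic term goes back to
Nash~\cite{Nash}, and we superpose them in the manner of De~Lellis and
Sz\'ekelyhidi~\cite{DS}. An elliptic resolvent reduces the problem to a
contraction, as in G\"unther's work on isometric embeddings~\cite{Gun}. A
combination of oscillations and elliptic theory was applied to the Einstein
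constraints by Touati~\cite{Tou}.

We next show that every half-flat structure on a closed manifold is a smooth
limit of analytic ones whose evolution has holonomy \textit{equal} to $G_2$
(Theorem~\ref{dense}). Bryant's obstruction therefore disappears after an
arbitrarily small perturbation.

The final section is topological, and independent of the others. It replaces
$M\times I$ by an arbitrary non-compact spin 7-manifold, and shows that this
immerses in the Bryant--Salamon space $\Lambda^2_-S^4$ and so has a metric with
holonomy $G_2$ (Theorem~\ref{open}). As in~\cite{CS}, the metrics obtained are
in general incomplete. Manifolds are connected and without boundary unless we
say otherwise, and spaces of smooth sections have the $C^\infty$ topology.

\section{Pointwise SU(3) structures}

Write $\Lambda^i=\Lambda^i(\R^6)^*$ and
\[F=\Lambda^2\oplus\Lambda^3,\qquad V=\Lambda^3\oplus\Lambda^4,\qquad
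E=\Lambda^5\oplus\Lambda^6.\]
In terms of $\w_1=e^{12}+e^{34}$, $\w_2=e^{13}-e^{24}$ and $\w_3=e^{14}+e^{23}$,
the standard structure is
\[\w=\w_1+e^{56},\qquad \psi_++i\psi_-=(\w_2+i\w_3)\we(e^5+ie^6).\]
We identify it with the point $s_0=(\psi_+,\frac12\w^2)$ of $V$. Its orbit
$K\cong GL^+(6,\R)/SU(3)$ has codimension $7$.

The orbits of the two components of $s_0$ are open~\cite{Hit}. A 3-form $\psi$
in the first determines an almost complex structure $J$ and a $(3,0)$-form
$\psi+i\hat\psi$. A 4-form $\sigma$ in the second equals $\frac12\w^2$ for a
unique $\w$ with $\w^3>0$. The map
\[\Phi(\psi,\sigma)=\bigl(\w\we\psi,\
\tfrac14\psi\we\hat\psi-\tfrac16\w^3\bigr)\in E\]
is real analytic and equivariant, and vanishes on $K$. Expand it as
\begin{equation}\label{taylor}
\Phi(s_0+z)=Lz+Q(z)+\Phi_3(z),
\end{equation}
with $L$ linear, $Q$ quadratic and $\Phi_3(z)=O(|z|^3)$.

\begin{stm}{Lemma}\label{alg}
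{\rm(i)} For every covector $\xi\ne0$, the map $L_\xi\colon F\to E$ given by
$L_\xi\beta=L(\xi\we\beta)$ is onto.

{\rm(ii)} There exist $w,w'\in(e^6\we F)\cap\ker L$ and $q\in E$ such that
$Q(w+tw')=tq$ for all $t\in\R$, and the $SU(3)$-orbit of $q$ spans $E$.

{\rm(iii)} The vector $w$ is tangent to $K$, and the corresponding variation $h$
of the metric is a non-zero element of $S^2\langle e^1,\dots,e^4\rangle$.
\end{stm}

\nit{Proof} Since $SU(3)$ is transitive on $S^5$, we may take $\xi=e^6$ in (i).
For $i=1,2,3$, the variation $(0,\w_i\we e^{56})$ changes $\w$ to first order by
$e^{56},\w_2,\w_3$ respectively. Its images under $L$ are
\[(0,-e^{123456}),\qquad(2e^{12345},0),\qquad(-2e^{12346},0).\]
For $i\le4$, the first component of $L(e^i\we e^{56},0)$ is
$\w_1\we e^i\we e^{56}$. These seven images span $E$.

Let $x,y$ be anti-self-dual 2-forms on $\R^4$, with the inner product defined by
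$x\we y=-2\langle x,y\rangle e^{1234}$. Put
\[z(x,y)=(-x\we e^6,\ y\we e^{56})\in e^6\we F,\qquad r_x=\sqrt{1-|x|^2}.\]
For small $x,y$, the pair $s_0+z(x,y)$ has
\begin{equation}\label{family}
\w=\frac{\w_1+y}{r_y}+r_ye^{56},\qquad
\psi+i\hat\psi=\Bigl(\w_2+i\,\frac{\w_3+x}{r_x}\Bigr)\we(e^5+ir_xe^6).
\end{equation}
Hence $\Phi(s_0+z(x,y))=
\bigl(2r_y^{-1}\langle x,y\rangle e^{12346},\,(r_x-r_y)e^{123456}\bigr)$. It
follows that $Lz(x,y)=0$ and
\[Q(z(x,y))=\bigl(2\langle x,y\rangle e^{12346},\
\tfrac12(|y|^2-|x|^2)e^{123456}\bigr).\]
Choose $x,y$ orthonormal, and set $w=z(x,y)$ and $w'=z(y-x,x+y)$. Then
$Q(w+tw')=tq$ with $q=(4e^{12346},2e^{123456})$. The orbit of $q$ spans $E$
because $\Lambda^5$ and $\Lambda^6$ are inequivalent irreducible
$SU(3)$-modules.

By \eqref{family}, $s_0+tw$ lies in $K$ for small $t$. Its metric is the sum of
$(e^5)^2+(1-t^2)(e^6)^2$ and a metric on $\R^4$ whose self-dual forms are
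spanned by $\w_1+ty,\ \w_2,\ \w_3+tx$. This subspace moves to first order in
$t$, which gives (iii).\qed

For $\eps>0$, put
\[K_\eps=\{s+n:\ s\in K,\ n\perp T_sK,\ |n|<\eps\},\]
where orthogonality and norm refer to the metric of $s$. The action of
$GL^+(6,\R)$ is proper near $K$, since the symmetric part of $\w(\cdot,J\cdot)$
is an equivariant choice of metric there. By the slice theorem we may fix
$\eps_0$ such that, for $\eps\le\eps_0$, the set $K_\eps$ is an invariant open
tubular neighbourhood of $K$, with retraction $s+n\mapsto s$. Since $L$ is onto,
we may also suppose that $K$ is the zero set of $\Phi$ in $K_{\eps_0}$.

Until the end of Section~5, $M$ is a closed oriented 6-manifold, and
$F,V,E,K,K_\eps$ also denote the associated bundles. An $SU(3)$-structure is a
section $s$ of $K$, and it is half-flat if and only if $ds=0$. Any section $s$
of $K$ determines bundle maps $L,Q,\Phi_3$ by \eqref{taylor}, and operators
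\[P=L\circ d\colon\Gamma(F)\to\Gamma(E),\qquad \Delta=PP^*.\]
The operator $\Delta$ is non-negative and self-adjoint, and it is elliptic by
Lemma~\ref{alg}(i).

\begin{stm}{Definition}
A half-flat structure is {\rm regular} if $\ker P^*=0$, or equivalently if
$\Delta$ is invertible.
\end{stm}

\noindent This is an open condition, independent of the metric used to form the
adjoint. It is the analogue of the Fischer--Marsden criterion~\cite{FM} for the
Einstein constraints.

\section{Approximate half-flat structures}

Let $D$ be a closed disc of dimension $k\ge0$. All families are understood to be
continuous in their parameters. We need the parametric holonomic approximation
theorem of Eliashberg and Mishachev~\cite[Theorem~3.1.2]{EM}, in the following
case.

Let $j_p$, $p\in D$, be sections of the 1-jet bundle of a vector bundle over
$M\times I$, where $I$ is an open interval containing $0$. Suppose that $j_p$ is
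the 1-jet of a section $\beta_p$ for $p$ near $\partial D$. Then there are
arbitrarily $C^0$-small diffeotopies $H_p^r$, $0\le r\le1$, of $M\times I$, and
sections $\tilde\beta_p$ defined near $H_p^1(M\times0)$ whose 1-jets are
arbitrarily $C^0$-close to $j_p$. For $p$ near $\partial D$, one has
$H_p^r=\mathrm{id}$ and $\tilde\beta_p=\beta_p$.

The next lemma adapts the argument of~\cite[Section~5]{CN} to pairs of forms.

\begin{stm}{Lemma}\label{approx}
Let $s_p$, $p\in D$, be a family of $SU(3)$-structures that are half-flat for
$p$ near $\partial D$, and let $0<\eps\le\eps_0$. Then $(s_p)$ is homotopic,
relative to $\partial D$ and through sections of $K_\eps$, to a family $(u_p)$
with $du_p=0$. If $[s_p]$ equals a fixed class $c\in H^3(M,\R)\oplus H^4(M,\R)$
for all $p$ near $\partial D$, we can arrange that $[u_p]=c$ for all $p$.
\end{stm}

\nit{Proof} Let $\mathcal V\subset(\Lambda^3\oplus\Lambda^4)(\R^7)^*$ consist of
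the pairs whose restriction to every oriented hyperplane lies in $K_\eps$. This
set is $GL(7,\R)$-invariant, and open by compactness of $S^6$. It contains the
standard $G_2$ pair
\[(\varphi,*\varphi)=(\psi_++\w\we dt,\ \tfrac12\w^2+\psi_-\we dt),\]
because $G_2$ is transitive on oriented hyperplanes. Therefore
\[\Theta_p=s_p+d\bigl(t\,\w_p,\,-t\,\psi_{-,p}\bigr)\]
is a section of $\mathcal V$ over $M\times I$ if $I$ is small enough, and it
restricts to $s_p$ on $M\times0$.

Extend the classes $[s_p]$ continuously from a neighbourhood of $\partial D$ to
$D$, using the constant $c$ if it is given. Let $u_p^0$ be their harmonic
representatives for a fixed metric, pulled back to $M\times I$. By Hodge theory
on $M$ and a cut-off in $p$, there is a family $\beta_p$ of pairs of forms on
$M\times I$ with $\Theta_p=u^0_p+d\beta_p$ for $p$ near $\partial D$.

The exterior derivative factors through a surjective bundle map $\bar d$ on
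1-jets. Choose a right inverse $\bar d^{\,+}$, and apply holonomic approximation
to
\[j_p=j^1\beta_p+\bar d^{\,+}(\Theta_p-u_p^0-d\beta_p).\]
Since $u^0_p+\bar dj_p=\Theta_p$, we may suppose that the segment from
$\Theta_p$ to $u^0_p+d\tilde\beta_p$ lies in $\mathcal V$ along
$H_p^1(M\times0)$. Put
\[u_p=(H_p^1|_{M\times0})^*(u_p^0+d\tilde\beta_p).\]
This is closed and has the class of $u_p^0$. The homotopy consists of
$(H_p^r|_{M\times0})^*\Theta_p$ followed by the pullback of the segment.\qed

\nit{Remark} The lemma gives no control on the geometry of $u_p$ as $\eps\to0$.
The threshold below which the error can be removed must therefore be independent
of $u_p$.

\section{Oscillating SU(3) structures}

Fix a family $u_p=s_p+n_p$, $p\in D$, of closed sections of $K_{\eps_0}$, where
$s_p$ now denotes the retraction of $u_p$ to $K$. We usually omit $p$. Norms and
the operators $L,Q,P,\Delta$ refer to $s$. So does the canonical
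$SU(3)$-connection $\nabla$, whose parallel transport preserves $s$ and commutes
with $\Phi$. A constant is called \textit{universal} if it depends only on $k$.
Other constants may depend on the family, but not on $p$ or on the parameters
$\de,\la,\mu,\nu$ introduced below.

Let $[f]$ be the H\"older seminorm of exponent $\frac12$, defined by parallel
transport along geodesics shorter than a fixed lower bound for the injectivity
radii. For $\nu\ge1$, set
\[\|f\|_{0,\nu}=\sup|f|+\nu^{-1/2}[f],\qquad
\|f\|_{2,\nu}=\sum_{i=0}^2\nu^{-i}\|\nabla^if\|_{0,\nu}.\]
These are the $C^{0,1/2}$ and $C^{2,1/2}$ norms at length scale $1/\nu$. For
$\nu\le\la$ we have
\begin{equation}\label{scales}
\|f\|_{0,\la}\le\|f\|_{0,\nu}\le(\la/\nu)^{1/2}\|f\|_{0,\la}.
\end{equation}

Choose $g_1,\dots,g_7\in SU(3)$ such that the $g_iq$ form a basis of $E$. At a
given point of $M\times D$, take an adapted coframe and local functions
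$\theta_1,\dots,\theta_7$ on $M$ with $d\theta_i=\frac32g_ie^6$ at that point.
Extend the $g_i$-transform of the coframe to a local adapted coframe with sixth
member $d\theta_i/|d\theta_i|$. In it, the tensors $w,w',q$ define local
sections $w_i,w_i',q_i$. On a small neighbourhood, $1\le|d\theta_i|\le2$, and
the $q_i$ form a basis of $E$ whose dual basis $\ell_i$ is universally bounded.

Since $\dim(M\times D)=k+6$, the cover by these neighbourhoods has a finite open
refinement consisting of $k+7$ families of pairwise disjoint sets. We thus have
the above data on each of $k+7$ open sets covering $M\times D$. Choose smooth
functions supported in these sets, whose squares sum to $2$. Number all the data
by a single index $j=1,\dots,7(k+7)$, and let $\chi_j$ be the corresponding
cut-off function, so that each cut-off occurs seven times. Finally, replace
$\theta_j$ by $4^j\theta_j$.

Let $\vt$ range over the functions $2\theta_j$ and $\theta_j\pm\theta_i$ with
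$i<j$. Wherever they are defined, $|d\theta_j|$ and $|d\vt|$ lie between $1$ and
a universal constant. For $a\in\Gamma(E)$ and $\la$ large, put
\[Y=\sum_j\chi_j\bigl(w_j+\ell_j(a)w_j'\bigr)\cos\la\theta_j.\]
We have $\frac12\sum\chi_j^2\ell_j(a)q_j=a$, so Lemma~\ref{alg}(ii) gives
\begin{equation}\label{mean}
LY=0,\qquad Q(Y)=a+\sum_\vt m_\vt\cos\la\vt.
\end{equation}
Here $m_\vt$ is a polynomial of degree at most $2$ in $a$, independent of $\la$
and compactly supported in the domain of $\vt$.

We next replace $Y$ by an exact form, and cancel the oscillating terms of
\eqref{mean}. Write $L_\xi^+=L_\xi^*(L_\xi L_\xi^*)^{-1}$, and define sections
of $F$ by
\[\beta_j=\chi_j|d\theta_j|^{-2}\,d\theta_j\lrcorner
\bigl(w_j+\ell_j(a)w_j'\bigr),\qquad
\gamma_j=L^+_{d\theta_j}P\beta_j,\qquad \zeta_\vt=L^+_{d\vt}m_\vt.\]
Since $w_j,w'_j\in d\theta_j\we F$, we have
$Y=\sum d\theta_j\we\beta_j\cos\la\theta_j$. For $\de>0$, put
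\begin{align*}
W(a)&=d\Bigl(\la^{-1}\sum\beta_j\sin\la\theta_j
+\la^{-2}\sum\gamma_j\cos\la\theta_j
-\de\la^{-1}\sum\zeta_\vt\sin\la\vt\Bigr),\\
N(a)&=\sum(P\gamma_j)\cos\la\theta_j.
\end{align*}
Each $P\gamma_j$ is an affine differential expression of order $2$ in $a$, with
coefficients independent of $\de$ and $\la$. When $L$ is applied to $W(a)$, the
terms $\la^{-1}(P\beta_j)\sin\la\theta_j$ cancel, and we obtain
\begin{equation}\label{LW}
\de^{-1}LW(a)+Q(Y)=a+\de^{-1}\la^{-2}N(a)-\la^{-1}\sum(P\zeta_\vt)\sin\la\vt.
\end{equation}

Given $\mu>0$ and a second section $b$ of $E$, our perturbation of $u$ is the
exact form
\begin{equation}\label{ansatz}
v=\de\,W(a)+\de^2\mu^{-2}dP^*b.
\end{equation}
Thus $u+v=s+\de(Y+X)$, where
\[X=\de^{-1}n+(W(a)-Y)+\de\mu^{-2}dP^*b.\]
By \eqref{taylor} and \eqref{LW},
\begin{equation}\label{expand}
\de^{-2}\Phi(u+v)=a+\mu^{-2}\Delta b+\de^{-1}\la^{-2}N(a)+R(a,b),
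\end{equation}
with
\[R(a,b)=\de^{-2}Ln-\la^{-1}\sum(P\zeta_\vt)\sin\la\vt
+\bigl(Q(Y+X)-Q(Y)\bigr)+\de^{-2}\Phi_3\bigl(\de(Y+X)\bigr).\]

\begin{stm}{Lemma}\label{errors}
There is a constant $C$ with the following property. Suppose that $\la$ is
large, $1\le\nu\le\la$, $\|n\|_{0,\la}\le\de^3$, and
\[\eta=\de+\nu/\la+\de\nu^2/\mu^2\le1/C.\]
On the set $\|a\|_{2,\nu},\|b\|_{2,\nu}\le1$, we then have
\[\|N(a)\|_{0,\la}\le C\nu^2,\qquad
\|X\|_{0,\la}+\|R(a,b)\|_{0,\la}\le C\eta,\]
and the first derivatives with respect to $(a,b)$ obey the same bounds. There
exists $\nu_0\ge1$, depending on the family, such that $C$ may be taken
universal for $\nu\ge\nu_0$.
\end{stm}

\nit{Proof} The norms are submultiplicative up to a universal factor. For large
$\la$, multiplication by any of the sines or cosines above is universally
bounded for $\|\cdot\|_{0,\la}$, on sections with the supports in question.

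The coefficients of $\beta_j$, $m_\vt$, $L$ and the operators $L^+$ have
universally bounded pointwise norms. Only finitely many of their derivatives,
and of those of the torsion and curvature of $\nabla$, enter the estimates.
These are dominated by the corresponding powers of $\nu$ once $\nu\ge\nu_0$.
Hence each of the at most two differentiations in an amplitude costs a factor
$C\nu$, where $C$ is universal if $\nu\ge\nu_0$. With \eqref{scales}, this gives
the bound for $N$, and
\[\|Y\|_{0,\la}\le C,\qquad \|W(a)-Y\|_{0,\la}\le C(\nu/\la+\de),\qquad
\|dP^*b\|_{0,\la}\le C\nu^2.\]
The bound for $X$ follows.

The four terms of $R$ are bounded by $C\de$, $C\nu/\la$, $C\eta$ and $C\de$
respectively. For the last, note that $\de^{-3}\Phi_3(\de z)$ is a smooth
function of $(\de,z)$, including at $\de=0$, and is the same in every adapted
frame. Since $N,Y,X,P\zeta_\vt$ are polynomials of degree at most $2$ in the
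2-jet of $(a,b)$, the same reasoning applies to derivatives with respect to
$(a,b)$.\qed

\section{The h-principle}

We shall make \eqref{expand} vanish with the help of the resolvent
\[S=(1+\mu^{-2}\Delta)^{-1}.\]
Let $\Pi$ be the $L^2$ projection onto the sum of the eigenspaces of $\Delta$
with eigenvalue at most $1$. It is used only in estimates, so it need not depend
continuously on $p$.

\begin{stm}{Lemma}\label{res}
{\rm(i)} After increasing $\nu_0$, we have $\|Sf\|_{2,\mu}\le C\|f\|_{0,\mu}$
for all $\mu\ge\nu_0$, with $C$ universal.

{\rm(ii)} For $\mu>0$ in any bounded interval, there are constants such that
\[\|\Pi f\|_{C^m}+\|S\Pi f\|_{C^m}\le C_m\|\Pi f\|_{L^2},\qquad
\|S(1-\Pi)f\|_{2,1}\le C\mu^2\|f\|_{0,1}.\]
\end{stm}

\nit{Proof} (i) Multiply lengths by $\mu$, and use normal coordinates and an
adapted frame about any point. On a ball of fixed radius $2\rho$, the
coefficients of $S^{-1}$ converge smoothly as $\mu\to\infty$, uniformly in the
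point and in $p$. The limit is one fixed operator with constant coefficients on
$\R^6$, with symbol $1+L_\xi L_\xi^*\ge1+C^{-1}|\xi|^2$. It is an isomorphism
$C^{2,1/2}(\R^6)\to C^{0,1/2}(\R^6)$.

Apply the resulting estimate to $Sf$ times a cut-off between radii $\rho$ and
$2\rho$, and take the supremum over all centres. This gives
\[\|Sf\|_{2,\mu}\le C\|f\|_{0,\mu}+\bigl(C/\rho+o(1)\bigr)\|Sf\|_{2,\mu}\]
with $C$ universal. The last term is absorbed by choosing first $\rho$ and then
$\mu$ large.

(ii) The $L^2$ norms of $\Delta^i\Pi f$ and $\Delta^iS\Pi f$ are at most
$\|\Pi f\|_{L^2}$ for every $i$, so the first bound follows from elliptic
estimates. The section $y=S(1-\Pi)f$ satisfies $\|y\|_{L^2}\le\mu^2\|f\|_{L^2}$
and $(\Delta+\mu^2)y=\mu^2(1-\Pi)f$, so the second follows from the Schauder
estimate. The constants are uniform in $p$ because $D$ is compact.\qed

The next result serves two purposes. With $\de$ fixed, it corrects an
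approximate solution. As $\de\to0$, it joins a given half-flat structure,
regular or not, to its corrected version.

\begin{stm}{Proposition}\label{correct}
There is a universal $\de_0>0$ with the following property. Let $u_p=s_p+n_p$,
$p\in D$, be a family of closed sections of $K_{\eps_0}$. Then there exist
$\la_0$, a continuous decreasing function
$\tau\colon[\la_0,\infty)\to(0,\de_0]$ that is $O(\la^{-m})$ for every $m$, and
a continuous family of smooth exact sections $v=v(p,\de,\la)$ of $V$, defined
whenever
\[\la\ge\la_0,\qquad\tau(\la)\le\de\le\de_0,\qquad\|n_p\|_{0,\la}\le\de^3,\]
such that

{\rm(i)} $u_p+v$ is a regular half-flat structure, and the segment from $u_p$ to
$u_p+v$ lies in $K_{\eps_0}$;

{\rm(ii)} for each $m$ there are constants $C_m,d_m$ such that
$\|v\|_{C^m}\le C_m\de\la^{d_m}$ whenever $n_p=0$ and $\de\la\le1$.
\end{stm}

\nit{Proof} Define $\mu>0$ by
\begin{equation}\label{mu}
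\mu^2=\de\la+\de^2\la^2,\qquad\hbox{so that}\qquad
\frac{\mu^2}{\de\la^2}=\de+\la^{-1}.
\end{equation}
For an unknown $f\in C^{0,1/2}(E)$, substitute into \eqref{ansatz} the sections
\[a=Sf,\qquad b=a-B(f),\qquad\hbox{where}\quad B(f)=\de^{-1}\la^{-2}S\,N(Sf).\]
Since $\mu^{-2}\Delta S=1-S$, equation \eqref{expand} becomes
\begin{equation}\label{fix}
\de^{-2}\Phi(u+v)=f+T(f),\qquad T(f)=B(f)+R\bigl(Sf,\,Sf-B(f)\bigr).
\end{equation}
We show that $-T$ is a contraction in two overlapping ranges of the parameters.
The map $B$ is affine, so a bound for it on the unit ball also bounds its
derivative.

\nit{Case 1: $\de\la\ge\nu_0$} Take $\nu=\mu$. Then
$\de\le\nu/\la\le\sqrt2\,\de$ and $\eta\le4\de$. The constants in
Lemmas~\ref{errors} and~\ref{res}(i) are universal. For $\|f\|_{0,\nu}\le1$,
these lemmas and \eqref{scales} give
\[\|B(f)\|_{2,\nu}\le C\de^{-1}\la^{-2}\cdot\de^{-1/2}\nu^2\le C\de^{1/2}.\]
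If $\de_0$ is small, $a$ and $b$ therefore lie in the unit ball of
$\|\cdot\|_{2,\nu}$ when $f$ lies in a ball of some universal radius. There
$\|R\|_{0,\nu}\le C\de^{-1/2}\eta\le C\de^{1/2}$, and likewise for its
derivative. So $T$ and its derivative are bounded by $C\de^{1/2}$, and $-T$ is a
contraction of this ball for a universal choice of $\de_0$.

\nit{Case 2: $\de\la\le2\nu_0$} Take $\nu=1$, and allow constants to depend on
the family. Now $\mu$ is bounded and $\de/\mu^2\le\la^{-1}$, so
$\eta\le C\la^{-1}$. Let $\|f\|_{0,1}\le1$. By Lemma~\ref{res}(ii), we can write
$a=a_0+a_1$, where $a_0=S\Pi f$ is bounded in every $C^m$ and
$\|a_1\|_{2,1}\le C\mu^2$.

Unit vectors in the image of $\Pi$ are also bounded in every $C^m$. Pair
$N(a_0)$ with such a vector and integrate by parts repeatedly, using
$|d\theta_j|\ge1$. This shows that $\|\Pi N(a_0)\|_{L^2}\le C_m\la^{-m}$ for
every $m$. Choose $\tau$ to be a positive, continuous, decreasing majorant of
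$\inf_mC_m\la^{-m}$ that decays faster than every power. Then
\[\|\Pi N(a)\|_{L^2}\le\tau(\la)+C\mu^2,\qquad\|N(a)\|_{0,1}\le C\la^{1/2}.\]
By Lemma~\ref{res}(ii), \eqref{mu} and the assumption $\tau(\la)\le\de$,
\[\|B(f)\|_{2,1}\le C\,\frac{\tau(\la)+\mu^2\la^{1/2}}{\de\la^2}
\le C\la^{-1/2}.\]
On a smaller ball, of radius independent of $\de$ and $\la$,
Lemma~\ref{errors} and \eqref{scales} bound $R$ and its derivative by
$C\la^{1/2}\eta\le C\la^{-1/2}$. So $-T$ is a contraction of this ball if
$\la_0$ is large, and its fixed point has norm $O(\la^{-1/2})$.

\smallbreak
Where the two cases overlap, their norms are uniformly equivalent. For large
$\la_0$ the second fixed point then lies in the first ball, and the two
coincide. We have found a solution $f$ of $\Phi(u+v)=0$ that depends
continuously on $(p,\de,\la)$ in $C^{0,1/2}$. In both cases $|n|+|v|\le C\de$
with $C$ universal. For small $\de_0$, the segment in (i) thus lies in
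$K_{\eps_0}$, and $u+v$ is a section of $K$.

\nit{Smoothness} By the definition of $B$ and by \eqref{expand}, the pair
$(a,b)\in C^{2,1/2}$ solves the differential system
\begin{equation}\label{system}
\begin{aligned}
\Delta(a-b)&=-\mu^2(a-b)+(\de+\la^{-1})N(a),\\
\Delta b&=-\mu^2a-(\de+\la^{-1})N(a)-\mu^2R(a,b).
\end{aligned}
\end{equation}
Second derivatives enter $R$ only through $X$, in which $\nabla^2a$ and
$\nabla^2b$ have coefficients $O(\la^{-2})$ and $O(\de\mu^{-2})$. The partial
derivatives of the right-hand sides with respect to $\nabla^2a,\nabla^2b$ are
therefore $O(\de+\la^{-1})$, with a universal constant. For small $\de_0$ and
large $\la_0$, the system is elliptic at our solution, which is consequently
smooth~\cite[Chapter~6]{Mor}. The higher Schauder estimates are locally uniform
in $(p,\de,\la)$, so interpolation gives continuity in $C^\infty$.

\nit{Regularity of $u+v$} The derivative of \eqref{fix} with respect to $f$ is
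onto $C^{0,1/2}(E)$. Each of its values has the form $D\Phi_{u+v}(d\beta)$ with
$\beta\in C^{1,1/2}(F)$. A section in the kernel of the adjoint of
$D\Phi_{u+v}\circ d$ is orthogonal to all these values, and so vanishes. This
completes (i).

\nit{Higher derivatives} Suppose that $n=0$ and $\de\la\le1$, so that we are in
Case~2. Regard the right-hand sides of \eqref{system} as functions of the point
and the 2-jet of $(a,b)$. Along the solution, their partial derivatives of any
given order are bounded by a power of $\la$, uniformly in $\de$. Here we use
$\de\mu^{-2}\le\la^{-1}$ and the smoothness of $\de^{-3}\Phi_3(\de z)$. Their
first derivatives with respect to $\nabla^2a,\nabla^2b$ are $O(\la^{-1})$ in
$\|\cdot\|_{0,\la}$, and hence $O(\la^{-1/2})$ in $\|\cdot\|_{0,1}$.

Differentiate \eqref{system} $m$ times. The terms of order $m+2$ on the right
can be absorbed in the $C^{2,1/2}$ Schauder estimate for the operator on the
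left, for a choice of $\la_0$ independent of $m$. The other terms are bounded in
$C^{0,1/2}$ by a polynomial in $\la$ and $\|(a,b)\|_{C^{m+1,1/2}}$. By
induction, each $C^m$ norm of $(a,b)$ is bounded by a constant times a power of
$\la$. Now (ii) follows from \eqref{ansatz}, since
$\de^2\mu^{-2}\le\de/\la$.\qed

Let $\cS$ be the space of $SU(3)$-structures on $M$ compatible with its
orientation, and $\cH\subset\cS$ the subspace of half-flat ones. For
$c\in H^3(M,\R)\oplus H^4(M,\R)$, let $\cH_c\subset\cH$ be defined by
$([\psi_+],[\frac12\w^2])=c$. Our main result is

\begin{stm}{Theorem}\label{main}
Let $M$ be a closed oriented 6-manifold. For every $c$, the inclusion
$\cH_c\to\cS$ is a weak homotopy equivalence. So is the inclusion $\cH\to\cS$.
\end{stm}

\nit{Proof} For each $k\ge0$, we must deform a given map
$(D,\partial D)\to(\cS,\cH_c)$ into $\cH_c$, relative to $\partial D$. After a
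radial reparametrization, a neighbourhood of $\partial D$ maps into $\cH_c$.
Apply Lemma~\ref{approx} with $\eps=\min(\eps_0,\frac12\de_0^3)$, and then
Proposition~\ref{correct} to the resulting family $u_p$. This order of choices
is legitimate because $\de_0$ is universal.

Since $\sup|n_p|\le\frac12\de_0^3$, there is a $\la_1\ge\la_0$ such that
$\|n_p\|_{0,\la_1}\le\de_0^3$ for all $p$. For $p\in\partial D$ we have $n_p=0$.
Attach the collar $\partial D\times[\la_1,\infty]$ to $D$ to form a larger disc
$D'$, and extend $u$ to be independent of the collar coordinate $\la$. Put
$\de(\la)=\de_0\tau(\la)/\tau(\la_1)$, which lies in $[\tau(\la),\de_0]$, and
define
\[v=\begin{cases}
v(p,\de_0,\la_1)&\hbox{on }D,\\
v(p,\de(\la),\la)&\hbox{on }\partial D\times[\la_1,\infty),\\
0&\hbox{on }\partial D\times\{\infty\}.
\end{cases}\]
As $\de(\la)$ decays faster than every power of $\la$,
Proposition~\ref{correct}(ii) shows that $v$ is continuous on $D'$ in the
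$C^\infty$ topology.

The family $u+v$ takes values in $\cH_c$. The homotopy of Lemma~\ref{approx},
followed by $u+tv$ for $0\le t\le1$, joins the original family to it through
sections of $K_{\eps_0}$, relative to the boundary. Composing with the
retraction $K_{\eps_0}\to K$ gives the required homotopy in $\cS$. The proof for
$\cH$ is the same, with no condition on cohomology classes.\qed

For a fixed metric, an $SU(3)$-structure amounts to a spin structure together
with a real unit spinor field, up to sign. Such fields are sections of an
$S^7$-bundle over a 6-manifold, so they exist and are unique up to homotopy.
This yields

\begin{stm}{Corollary}\label{exist}
On a closed spin 6-manifold, every pair of classes in
$H^3(M,\R)\oplus H^4(M,\R)$ is represented by a half-flat structure. The path
components of $\cH$, and those of each $\cH_c$, are in bijection with the spin
structures on $M$.
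\end{stm}

\nit{Examples. 1} Every compact 6-dimensional nilmanifold has half-flat
structures in all cohomology classes, including those nilmanifolds which by
Conti's classification~\cite{Con} have no invariant one.

\nit{2} The structure of any compact Calabi--Yau 3-fold can be joined through
half-flat structures to one for which both $\psi_+$ and $\w^2$ are exact.

\section{Analytic G\boldmath$_2$ metrics}

Fix a real analytic structure on $M$. By~\cite{Hit,Bry}, an analytic half-flat
structure is the restriction to $M\times0$ of the pair $(\varphi,*\varphi)$ of a
torsion-free $G_2$-structure on $M\times I$, for some open interval $I$
containing $0$.

\begin{stm}{Theorem}\label{dense}
Let $M$ be a closed spin 6-manifold. For every $c$, the analytic structures
induced from a metric on $M\times I$ with holonomy equal to $G_2$ form a dense
subset of the non-empty space $\cH_c$.
\end{stm}

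\nit{Proof} Apply Proposition~\ref{correct} with $k=0$, $n=0$, $\de=\tau(\la)$
and $\la\to\infty$. It shows that regular structures are dense in $\cH_c$. It
therefore suffices to consider a non-empty open set $\mathcal O\subset\cH_c$ of
regular structures.

The second fundamental form of a hypersurface in a torsion-free $G_2$-manifold
is a fixed linear function of the intrinsic torsion of the induced
$SU(3)$-structure; see for example~\cite[Section~2.2]{Don}. Fix $x\in M$. The
Gauss equation then expresses the ambient curvature on $\Lambda^2T_xM$ as a
symmetric bilinear form $G(u)$. This is the Riemann tensor of $u$ plus a
function of its 1-jet, and we define $G(u)$ by the same formula for all
$u\in\cH_c$.

We claim that $\operatorname{rank}G\ge14$ somewhere in $\mathcal O$. Choose
$u\in\mathcal O$ at which the rank is maximal, and let $Z\in\ker G(u)$. If $v$
is exact and $Lv=0$, the implicit function theorem solves
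$\Phi(u+tv+dP^*f_t)=0$ with $f_t=O(t^2)$ in every $C^m$, since $\Delta$ is
invertible. The $f_t$ are smooth by ellipticity, so $v$ is tangent to a curve in
$\mathcal O$. The derivative $\dot G$ along this curve satisfies
\begin{equation}\label{null}
\dot G(Z,Z)=0,
\end{equation}
as otherwise the rank would increase.

Take any adapted coframe at $x$, and a function $\theta$ with $\theta(x)=0$ and
$d\theta(x)=e^6$. As in Section~3, there is a section $\beta$ of $F$, supported
near $x$, with $L(d\theta\we\beta)=0$ everywhere and $d\theta\we\beta=w$ at $x$.
The exact forms
\[v_\la=d(\la^{-3}\beta\sin\la\theta)
-dP^*\Delta^{-1}\bigl(\la^{-3}(P\beta)\sin\la\theta\bigr)\]
satisfy $Lv_\la=0$, and the second term is $O(\la^{-1/2})$ in $C^{2,1/2}$. As
$\la\to\infty$, the 1-jet of $v_\la$ at $x$ thus tends to zero, and its second
derivative tends to $-e^6\otimes e^6\otimes w$.

Regard $Z$ as a skew endomorphism. By the formula for the second-order part of
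the linearized Riemann tensor, the limit of \eqref{null} is
\[h(Ze_6,Ze_6)=0,\]
with $h$ as in Lemma~\ref{alg}(iii). This holds in every adapted frame. The
stabilizer $SU(2)$ of $e_6$ is transitive on the unit sphere of
$\langle e_1,\dots,e_4\rangle$, and $h\ne0$, so $Ze_6$ has no component in that
subspace. Since $Z$ is skew, $Z\xi\in\R J\xi$ for every vector $\xi$, and $Z$ is
a multiple of $J$. Hence $\dim\ker G(u)\le1$, which proves the claim.

It remains to approximate $u$ by analytic elements of $\cH_c$. The heat flow of
a fixed analytic metric provides analytic closed forms $u_i\to u$ in the class
$c$. Let $P_i^*$ be the adjoint of $D\Phi_{u_i}\circ d$ for this metric. Since
$u$ is regular, the implicit function theorem gives solutions of
\[\Phi(u_i+dP_i^*f_i)=0\]
for large $i$, with $f_i\to0$ in $C^\infty$. This is an analytic elliptic
system, so $f_i$ is analytic~\cite[Chapter~6]{Mor}.

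For large $i$, the structure $u_i+dP_i^*f_i$ lies in $\mathcal O$ and has
$\operatorname{rank}G\ge14$. The curvature operator of its extension to
$M\times I$ takes values in the holonomy algebra, which therefore has dimension
at least $14$. The holonomy group is contained in $G_2$, and so equals it.\qed

\nit{Remark} Density cannot be improved to equality, because of Bryant's smooth
structures that admit no extension~\cite{Bry}, and because a Calabi--Yau
structure evolves to a product metric.

\section{Open G\boldmath$_2$ manifolds}

Let $\M$ be a non-compact spin 7-manifold, possibly of infinite topological
type. It has the homotopy type of a complex of dimension at most $6$. We shall
compare it with the total space $\B$ of $\Lambda^2_-S^4$, on which Bryant and
Salamon~\cite{BS} constructed a metric with holonomy $G_2$. Three classical
facts are needed.

\smallbreak\noindent(a) The only non-zero homotopy group of $BSpin(7)$ in
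degrees at most $7$ is $\pi_4=\Z$. Spin bundles of rank $7$ over $\M$ are
therefore classified by the spin characteristic class
$\frac12p_1\in H^4(\M,\Z)$, which reduces modulo $2$ to $w_4$.

\smallbreak\noindent(b) On a complex of dimension at most $6$, an integral class
$x$ of degree $4$ is the pullback of a generator of $H^4(S^4,\Z)$ if and only if
$Sq^2x=0$ in mod $2$ cohomology (Steenrod~\cite{Ste}).

\smallbreak\noindent(c) Any fibrewise isomorphism $T\M\to T\B$ is homotopic,
through such maps, to the differential of an immersion (Phillips~\cite{Phi}).

\smallbreak
For closed manifolds, the first assertion below is well known; see~\cite{CN}.

\begin{stm}{Lemma}\label{wu}
The class $w_4(\M)$ vanishes, and $Sq^2x=0$ for every $x\in H^4(\M,\Z)$.
\end{stm}

\nit{Proof} A mod $2$ cohomology class vanishes if it does so on every compact
domain with smooth boundary. Such a domain is a retract of its double, which is
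a closed spin 7-manifold. It therefore suffices to prove both statements on a
closed spin 7-manifold.

There the Wu classes $v_1,v_2,v_3$ vanish by the spin condition, and $v_4$
vanishes because $Sq^4=0$ on $H^3$. Wu's formula gives $w_4=0$. For a mod $2$
class $y$ of degree $1$, we have $Sq^2y=0$, and $Sq^1x=0$ as $x$ is integral.
The Cartan formula gives
\[(Sq^2x)\,y=Sq^2(xy)=v_2\,xy=0.\]
Poincar\'e duality now implies that $Sq^2x=0$.\qed

\begin{stm}{Theorem}\label{open}
Every non-compact spin 7-manifold $\M$ immerses in $\Lambda^2_-S^4$. Every
$G_2$-structure on $\M$ is homotopic to a torsion-free one whose metric has
holonomy equal to $G_2$.
\end{stm}

\nit{Proof} The bundle $\Lambda^2_-$ over $S^4$ has first Pontryagin class
$p_1(S^4)-2e(S^4)$, which is four times a generator. Since $TS^4$ is stably
trivial, $\frac12p_1(\B)=2\gamma$ for a generator $\gamma$ of
$H^4(\B,\Z)\cong\Z$.

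By Lemma~\ref{wu}, we may write $\frac12p_1(\M)=2x$ with $x$ integral, and
$Sq^2x=0$. By (b), there is a map $f\colon\M\to S^4\subset\B$ with
$f^*\gamma=x$. By (a), $T\M$ and $f^*T\B$ are isomorphic as spin bundles. By
(c), there is an immersion $\iota\colon\M\to\B$ compatible with the orientations
and spin structures.

The pullback by $\iota$ of the Bryant--Salamon structure is torsion-free. For an
analytic connection, the local and restricted holonomy groups
coincide~\cite[Section~II.10]{KN}, so every connected open subset of $\B$ has
holonomy $G_2$. Hence so does $\M$.

Finally, a $G_2$-structure on $\M$ determines an orientation and a spin
structure, to which the above applies. Two $G_2$-structures that induce the same
ones are homotopic, since unit spinor fields are sections of an $S^7$-bundle and
$\M$ has homotopy dimension at most $6$.\qed

Taking $\M=M\times\R$, and restricting $(\varphi,*\varphi)$ to $M\times0$, we
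obtain the following form of~\cite[Theorem~4.2]{CS}.

\begin{stm}{Corollary}
For an oriented 6-manifold $M$, compact or not, the following are equivalent:
$M$ is spin; $M$ has a half-flat structure; $M\times\R$ has a metric with
holonomy equal to $G_2$.
\end{stm}

\nit{Remark} Completeness cannot be added to the conclusion. If $M$ is closed,
then $M\times\R$ has two ends, and a complete Ricci-flat metric on it splits by
the Cheeger--Gromoll theorem. Nor can non-compactness be dropped from
Theorem~\ref{open}, since a closed manifold with a torsion-free $G_2$-structure
has $b_3>0$. Unlike Theorem~\ref{main}, Theorem~\ref{open} does not prescribe
the classes $[\varphi]$ and $[*\varphi]$ and does not treat families. We have
not determined whether these refinements hold in seven dimensions.

\begin{thebibliography}{99}\small

\bibitem{Bry} R.~L.~Bryant, Nonembedding and nonextension results in special
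holonomy, in \textit{The Many Facets of Geometry}, Oxford Univ. Press, 2010;
arXiv:1205.7023.

\bibitem{BS} R.~L.~Bryant and S.~Salamon, On the construction of some complete
metrics with exceptional holonomy, \textit{Duke Math. J.} \textbf{58} (1989),
829--850.

\bibitem{CS} S.~Chiossi and S.~Salamon, The intrinsic torsion of $SU(3)$ and
$G_2$ structures, in \textit{Differential Geometry, Valencia 2001}, World
Scientific, 2002, 115--133.

\bibitem{Con} D.~Conti, Half-flat nilmanifolds, \textit{Math. Ann.}
\textbf{350} (2011); arXiv:0903.1175.

\bibitem{CN} D.~Crowley and J.~Nordstr\"om, New invariants of $G_2$-structures,
\textit{Geom. Topol.} \textbf{19} (2015); arXiv:1211.0269.

\bibitem{DS} C.~De~Lellis and L.~Sz\'ekelyhidi, Dissipative continuous Euler
flows, \textit{Invent. Math.} \textbf{193} (2013), 377--407.

\bibitem{Don} S.~Donaldson, Remarks on $G_2$-manifolds with boundary,
arXiv:1802.09694.

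\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \textit{Introduction to the
$h$-Principle}, Grad. Stud. Math. \textbf{48}, Amer. Math. Soc., 2002.

\bibitem{FM} A.~E.~Fischer and J.~E.~Marsden, Linearization stability of the
Einstein equations, \textit{Bull. Amer. Math. Soc.} \textbf{79} (1973),
997--1003.

\bibitem{FS} M.~Freibert and F.~Schulte-Hengesbach, Half-flat structures on
decomposable Lie groups, arXiv:1012.3714; Half-flat structures on indecomposable
Lie groups, arXiv:1110.1512.

\bibitem{Gun} M.~G\"unther, On the perturbation problem associated to isometric
embeddings of Riemannian manifolds, \textit{Ann. Global Anal. Geom.} \textbf{7}
(1989), 69--77.

\bibitem{Hit} N.~Hitchin, Stable forms and special metrics, in \textit{Global
Differential Geometry: The Mathematical Legacy of Alfred Gray}, Contemp. Math.
\textbf{288}, Amer. Math. Soc., 2001, 70--89.

\bibitem{KN} S.~Kobayashi and K.~Nomizu, \textit{Foundations of Differential
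Geometry}, Vol.~I, Interscience, 1963.

\bibitem{MS} T.~B.~Madsen and S.~Salamon, Half-flat structures on
$S^3\times S^3$, arXiv:1211.6845.

\bibitem{May} L.~H.~Mayther, Relative $h$-principles for closed stable forms,
arXiv:2309.08721.

\bibitem{Mor} C.~B.~Morrey, \textit{Multiple Integrals in the Calculus of
Variations}, Springer, 1966.

\bibitem{Nash} J.~Nash, $C^1$ isometric imbeddings, \textit{Ann. of Math.}
\textbf{60} (1954), 383--396.

\bibitem{Phi} A.~Phillips, Submersions of open manifolds, \textit{Topology}
\textbf{6} (1967), 171--206.

\bibitem{Ste} N.~E.~Steenrod, Products of cocycles and extensions of mappings,
\textit{Ann. of Math.} \textbf{48} (1947), 290--320.

\bibitem{Tou} A.~Touati, High-frequency solutions to the constraint equations,
\textit{Comm. Math. Phys.} \textbf{402} (2023), 97--140; arXiv:2206.13062.

\end{thebibliography}

\end{document}
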